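\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
\def\fB{\mathfrak{B}}
\def\ZZ{\mathbb{Z}}
\def\vrho{\varrho}
\newcommand{\1}{\mathbf{1}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\st}{\mathrm{st}}

\title{A local limit theorem for random walks on right-angled buildings and graph products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a dichotomy for symmetric bounded range random walks on irreducible graph products of groups, a class which includes right-angled Artin groups and the chamber sets of regular right-angled buildings. Either the walk is trapped by a proper parabolic subgroup, or its transition probabilities are asymptotic to $C\vrho^n n^{-3/2}$ and have a complete asymptotic expansion. No hyperbolicity or relative hyperbolicity is assumed. For buildings and Artin groups we show that trapping can be tested on products of four stars, and we deduce that simple random walk is never trapped if the defining graph is large and sparse. The results apply to bi-invariant measures on right-angled Kac-Moody groups. The proof uses Hardy inequalities along walls, in place of Ancona's inequalities, to analyse an operator valued fixed point equation.
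~\\
\newline{\scshape Keywords:} random walk, local limit theorem, right-angled building, Kac-Moody group, graph product, Green function
\newline {\scshape Mathematics Subject Classification:} 60B15, 60G50, 20E42, 20F65
\end{abstract}

\section{Introduction}

For a symmetric aperiodic random walk on $\ZZ^d$ with bounded range, the classical local limit theorem states that
$$
p^{(n)}(x,y)\sim Cn^{-d/2}.
$$
On a nonamenable group the transition probabilities decay exponentially, at a rate $\vrho<1$ called the spectral radius. One then looks for an estimate $p^{(n)}(x,y)\sim C(x,y)\vrho^nn^{-\alpha}$, and asks how the exponent $\alpha$ reflects the geometry of the group.

In the Lie theoretic setting the exponent is determined by the root system. This was proved by Bougerol~\cite{bougerol} for semisimple Lie groups, and there are analogues for isotropic random walks on affine buildings~\cite{CW,P3,PS}. These results rest on harmonic analysis.

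In the hyperbolic setting the exponent is $3/2$. This was shown by Lalley~\cite{La93} for free groups, and, for symmetric walks, by Gou\"ezel and Lalley~\cite{GL} for cocompact Fuchsian groups and by Gou\"ezel~\cite{Go} for all nonelementary hyperbolic groups. Free products were treated by Woess~\cite{W86} and by Cartwright and Soardi~\cite{CS}. Here a new phenomenon appears, since Cartwright~\cite{Ca88,Ca89} found walks on $\ZZ^d*\ZZ^d$ with exponent $d/2$ for $d\geq 5$. The closest result to ours is due to Dussaule~\cite{Du}. He proved that the exponent is $3/2$ on a relatively hyperbolic group, provided that the walk is not \textit{spectrally degenerate} along a peripheral subgroup in the sense of~\cite{DG}.

Gilch, M\"uller and Parkinson~\cite{GMP} proved a rate of escape theorem and a central limit theorem on Fuchsian buildings, as a step towards a theory of random walks on buildings and Kac-Moody groups of arbitrary type. Local limit theorems for non-spherical, non-affine buildings are listed as an open problem in~\cite[\S3.5]{Psurvey}. Many such buildings fall into neither of the above settings. No Plancherel formula is known for them, and they contain products of trees which overlap along unbounded sets, so that they are not relatively hyperbolic. Right-angled Artin groups present the same difficulty. In this paper we prove a local limit theorem in this situation, for all right-angled types.

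Let us describe the objects involved. Let $\cG$ be a finite graph with vertex set $S$, and let $\Gamma_s$, $s\in S$, be nontrivial finitely generated groups. The \textit{graph product} $\Gamma$ is the quotient of their free product in which $\Gamma_s$ and $\Gamma_t$ commute whenever $s$ and $t$ are adjacent. We always assume that $\Gamma$ is \textit{irreducible}, meaning that $|S|\geq 2$ and the complement of $\cG$ is connected. For $J\subseteq S$ the \textit{parabolic subgroup} $\Gamma_J$ is generated by the $\Gamma_s$ with $s\in J$. If every $\Gamma_s$ is $\ZZ$ then $\Gamma$ is a right-angled Artin group. If every $\Gamma_s$ is finite then $\Gamma$ is the set of chambers of a regular right-angled building, and all such buildings arise in this way.

Throughout, a \textit{random walk} on $\Gamma$ has transition probabilities $p(x,y)=p(x^{-1}y)$, where $p$ is symmetric and has finite support generating~$\Gamma$. Its Green function at the spectral radius is
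$$
G(x,y)=\sum_{n\geq 0}\vrho^{-n}p^{(n)}(x,y).
$$
This kernel never defines a bounded operator on $\ell^2(\Gamma)$. We say that $\Gamma_J$ \textit{traps} the walk if $G$ is already unbounded on $\ell^2(\Gamma_J)$. Equivalently, the first return operator to $\Gamma_J$ has norm~$1$ at the spectral radius, which is the analogue of spectral degeneracy. The walk is \textit{untrapped} if no $\Gamma_J$ with $J\neq S$ traps it. Our main results are the following.

\begin{thm}\label{thm:LLT}
Consider an untrapped random walk on an irreducible graph product~$\Gamma$. For all $x,y\in\Gamma$ there is an asymptotic expansion
$$
p^{(n)}(x,y)\sim \vrho^n\,n^{-3/2}\Big(c_0(x,y)+\frac{c_1(x,y)}{n}+\frac{c_2(x,y)}{n^2}+\cdots\Big),\qquad c_0(x,y)>0.
$$
If the walk has period $2$, then $n$ is restricted to the parity class in which $y$ can be reached from~$x$.
\end{thm}

Cartwright's examples are right-angled Artin groups, so the hypothesis cannot be dropped. As stated, it involves subgroups which may be almost as large as $\Gamma$. The next theorem makes it local. Write $\lk(s)$ for the set of neighbours of $s$ in $\cG$, and $\st(s)=\lk(s)\cup\{s\}$. Let $\Omega_k$ be the set of all products of $k$ elements of $\bigcup_{s}\Gamma_{\st(s)}$.

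\begin{thm}\label{thm:local}
Suppose that each $\Gamma_s$ has the rapid decay property (for example, it is finite or cyclic). A random walk on $\Gamma$ is untrapped if and only if $G$ is bounded on $\ell^2(\Omega_4)$.
\end{thm}

This criterion can be verified for a large class of simple random walks, giving a local limit theorem with no spectral hypothesis.

\begin{thm}\label{thm:SRW}
Suppose that each $\Gamma_s$ has the rapid decay property and a symmetric generating set $\Sigma_s\subseteq\Gamma_s\setminus\{1\}$ with $|\Sigma_s|\leq q$. Suppose that all vertices of $\cG$ have degree at most $r$, and that
$$
|S|\geq 2^{27}q^2(r+1)^6.
$$
Then simple random walk on $\Gamma$ with respect to $\bigcup_s\Sigma_s$ is untrapped, and so satisfies the conclusion of Theorem~\ref{thm:LLT}.
\end{thm}

For instance, this covers the right-angled Artin groups of all sufficiently large connected graphs of a given maximal degree. These groups are not relatively hyperbolic, and we know of no earlier local limit theorem for simple random walk on any of them. In the language of buildings we obtain the following.

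\begin{cor}\label{cor:building}
Let $\Delta$ be a regular right-angled building of irreducible type $(W,S)$, with $|S|\geq 2$. A symmetric irreducible isotropic random walk on $\Delta$ with bounded range is either trapped by a proper residue or satisfies the conclusion of Theorem~\ref{thm:LLT}. The second alternative holds for simple random walk if the thickness parameters are at most $q$, each generator commutes with at most $r$ others, and $|S|\geq 2^{27}q^2(r+1)^6$.

In particular, these statements apply to the walks induced by symmetric $B$-bi-invariant measures, supported on finitely many double cosets which generate the group, on a Kac-Moody group over a finite field with Weyl group~$W$.
\end{cor}

We do not treat non-symmetric walks, or Coxeter types that are not right-angled, and we do not determine the exponent of a trapped walk. The constants in Theorem~\ref{thm:LLT} come from a fixed point equation, and we have no closed formula for them.

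The proofs in~\cite{GL,Go,Du} are based on Ancona's inequalities, which say that the Green function is almost multiplicative along (relative) geodesics. In a graph product a long geodesic may pass from one product region to the next without meeting any bottleneck. We therefore work with whole walls, and with operator norms rather than pointwise estimates. Cutting $\Gamma$ along one family of walls gives a fixed point equation in a Banach lattice of kernels. It is a relative of Voiculescu's operator valued subordination~\cite{Vo}, and we analyse it by Lyapunov-Schmidt reduction, following the strategy of Lalley~\cite{La04}. The main difficulty is that walls can run parallel to one another, so that the linearised equation is not compact. We show that Hardy inequalities pass from parabolic subgroups to their products, and that this forces the linearisation to be quasi-compact.

The paper is organised as follows. Section~\ref{sect:2} collects the geometry of graph products. Section~\ref{sect:3} develops the Hardy inequalities and derives exponential decay of the Green operator. Theorem~\ref{thm:LLT} is proved in Section~\ref{sect:4}, and Theorem~\ref{thm:local} in Section~\ref{sect:5}. Appendix~\ref{app:A} contains the explicit estimates which give Theorem~\ref{thm:SRW}.

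\section{Graph products and right-angled buildings}\label{sect:2}

\subsection{Reduced words}

Fix finite symmetric generating sets $\Sigma_s$ of the groups $\Gamma_s$. Let $d$ be the word metric on $\Gamma$ for $\Sigma=\bigcup_s\Sigma_s$. Since $\Gamma$ is irreducible, $\st(s)\neq S$ for all~$s$.

We recall the normal form theorem of Green~\cite{green} (see also~\cite{AM}). A \textit{syllable} with \textit{label} $s$ is a nontrivial element of $\Gamma_s$. A word in syllables is \textit{reduced} if no two syllables with equal labels can be brought together by swapping consecutive syllables with adjacent labels. Every element has a reduced word, which is unique up to such swaps. Thus the syllables of an element are partially ordered, with $a<b$ if $a$ comes before $b$ in every reduced word. Minimal and maximal syllables are called \textit{initial} and \textit{final}.

If $x\in\Gamma_{J_1}\cdots\Gamma_{J_k}$, then a factorisation with the fewest syllables is a reduced word for $x$. It follows that $\Gamma_{J_1}\cdots\Gamma_{J_k}$ contains all prefixes of reduced words for its elements.

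\begin{lemma}\label{lem:parallel}
Suppose that $g$ has no initial or final syllable with label in $J$, and that $\Gamma_J\cap g\Gamma_Jg^{-1}\neq\{1\}$. Then $g\in\Gamma_{\lk(u)}$ for some $u\in J$.
\end{lemma}

\begin{proof}
Let $bg=gb'$ with $b,b'\in\Gamma_J\setminus\{1\}$. Both sides are reduced. Among the syllables of this element, those of $b$ form a lower set $I$, and those of $b'$ form an upper set $I'$ of the same size. The complement of $I'$ is a lower set spelling $g$. If it met $I$, then $g$ would have an initial syllable with label in $J$. So $I=I'$, and each syllable of $I$ is incomparable with all syllables of $g$. Take $u$ to be the label of a syllable in~$I$.
\end{proof}

\subsection{Walls and the star metric}

The following facts are standard consequences of the normal form (see~\cite{genevois} for a geometric account). The \textit{gate} of $x$ in a coset $g\Gamma_J$ is the unique $x'\in g\Gamma_J$ such that $x'^{-1}x$ has no initial syllable with label in $J$. It lies on a geodesic from $x$ to each point of the coset.

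A \textit{wall} of type $s$ is a coset $H=g\Gamma_{\st(s)}$. Since $\Gamma_{\st(s)}=\Gamma_s\times\Gamma_{\lk(s)}$, we may define $d_H(x,y)$ as the distance between the $\Gamma_s$-coordinates of the gates of $x$ and $y$ in $H$. We say that $H$ \textit{separates} $x$ and $y$ if $d_H(x,y)>0$. If $x^{-1}y=a_1\cdots a_n$ is reduced, with labels $s_1,\ldots,s_n$, then the walls separating $x$ and $y$ are the $n$ distinct walls $xa_1\cdots a_{i-1}\Gamma_{\st(s_i)}$, and
\begin{align}\label{eq:walls}
d(x,y)=\sum_Hd_H(x,y).
\end{align}
Moreover:
\begin{enumerate}
\item[(W1)] A wall separating two points of a coset $g\Gamma_J$ meets that coset. If $H$ separates $x$ and $y$, then both points lie within distance $d(x,y)$ of~$H$.
\item[(W2)] A wall separating the gates of $x$ and $y$ in a coset $g\Gamma_J$ separates $x$ and~$y$.
\end{enumerate}

The \textit{star metric} of Kim and Koberda~\cite{KK} is $d_*(x,y)=\min\{k\mid x^{-1}y\in\Omega_k\}$, where $\Omega_0=\{1\}$. We have $d_*\leq d$, and walls have $d_*$-diameter~$1$. Part~3 of the next lemma is a form of strong separation of walls~\cite{BC}.

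\begin{lemma}\label{lem:star}
Let $x,y\in\Gamma$, and let $H,H'$ be walls.
\begin{enumerate}
\item If $H$ separates $x$ and $y$, then $d_*(x,H)+d_*(H,y)\leq d_*(x,y)+1$.
\item If $x\in X\subseteq\Gamma$ and $0\leq j\leq d_*(X,y)-1$, then some wall separating $x$ and $y$ is at $d_*$-distance exactly $j$ from~$X$.
\item If $d_*(H,H')\geq 2$, then all points of $H$ have the same gate in~$H'$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The wall $H$ separates two consecutive points of a $d_*$-geodesic from $x$ to $y$. By (W1) it meets the coset of a star subgroup containing them.

2. List the walls along a reduced word from $x$ to $y$. The first contains $x$, the last contains $y$, and consecutive walls meet. So their $d_*$-distance from $X$ starts at $0$, increases by at most $1$ at each step, and ends at a value at least $d_*(X,y)-1$.

3. By (W1) and (W2), a wall separating two such gates would meet both $H$ and~$H'$.
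\end{proof}

\subsection{Trees and sectors}\label{sect:tree}

Fix $t\in S$, and put $A=\Gamma_{S\setminus\{t\}}$ and $B=\Gamma_{\lk(t)}$. Then $A\neq B$ and $\Gamma=A*_B(B\times\Gamma_t)$. Let $\cT$ be the Bass-Serre tree. Its vertices are the cosets of $A$ and the walls of type $t$, and its edges are the cosets of $B$. The geodesic from $A$ to $xA$ passes through the walls of type $t$ separating $1$ and $x$, in order.

For an edge $e=gB$, the \textit{sector} $D_e$ is the set of $x\in\Gamma$ such that $xA$ lies on the same side of $e$ as $gA$. It is connected in the Cayley graph, and each edge of the Cayley graph that leaves $D_e$ starts in $gB$. The set $D_e\setminus gA$ is a nonempty disjoint union of sectors, which we call the \textit{children} of $D_e$. The group $\Gamma$ is transitive on sectors, and the stabiliser of $D_B$ is~$B$.

\begin{lemma}\label{lem:free}
If $J\neq S$ and $\Gamma_J$ is infinite, then there is $w\in\Gamma$ such that $\Gamma_J$ and $w\Gamma_Jw^{-1}$ generate their free product.
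\end{lemma}

\begin{proof}
Choose $t\notin J$, and a closed path $t=t_0,t_1,\ldots,t_m=t$ in the complement of $\cG$ that visits every vertex. Let $a_i$ be a syllable with label $t_i$, and put $g=a_0\cdots a_{m-1}$ and $w=g^2a_0$. Lemma~\ref{lem:parallel} gives $B\cap gBg^{-1}=\{1\}$. The geodesic from $A$ to $wA$ contains the edges $B$, $gB$, $g^2B$, in this order. As $\Gamma_J$ fixes $A$ and $w\Gamma_Jw^{-1}$ fixes $wA$, no nontrivial element of either group fixes the edge $gB$. Now apply the ping-pong lemma to the two sides of this edge.
\end{proof}

\subsection{Right-angled buildings}

Let $(W,S)$ be a right-angled Coxeter system, and let $\cG$ join the pairs of distinct commuting generators. For given thickness parameters $(q_s)_{s\in S}$ there is a unique regular building of type $(W,S)$~\cite{HP}. Its chambers are the elements of the graph product of groups of orders $q_s+1$, its residues are the cosets of the parabolic subgroups, and left multiplication preserves the Weyl distance~\cite{davis}. So a symmetric irreducible isotropic walk with bounded range is a random walk on $\Gamma$ in our sense. Simple random walk on chambers corresponds to $\Sigma_s=\Gamma_s\setminus\{1\}$. Bi-invariant measures on Kac-Moody groups induce isotropic walks by~\cite[Corollary~1.3]{GMP}. Therefore Corollary~\ref{cor:building} is a special case of Theorems~\ref{thm:LLT} and~\ref{thm:SRW}.

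\begin{example}
Take a long cycle and replace each vertex by two nonadjacent vertices with the same neighbours. The resulting graph has degree $4$. Any graph product over it is generated by a chain of direct products of two infinite groups, in which consecutive terms have infinite intersection. Hence it is not hyperbolic relative to proper subgroups~\cite{BDM}. For each $q$, Corollary~\ref{cor:building} applies to simple random walk on the corresponding building once the cycle is long enough.
\end{example}

\section{The Green operator at the spectral radius}\label{sect:3}

\subsection{Good sets}

Put $\mu=p/\vrho$. By Kesten's theorem this kernel is a self-adjoint operator of norm $1$ on $\ell^2(\Gamma)$. Fix $L\geq 1$ such that $\mu(x,y)=0$ if $d(x,y)>L$, and write $N(\Omega)$ for the $L$-neighbourhood of a set $\Omega$. From now on a \textit{path} is a sequence of steps $(x,y)$ with $\mu(x,y)>0$, and its \textit{weight} is the product of these numbers. Inequalities between kernels are meant entry by entry.

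For $0\leq z\leq 1$ let $G_z=\sum_nz^n\mu^n$, so that $G=G_1$. For $0<z<1$ let $F_z(g)=G_z(1,g)/G_z(1,1)$ be the first passage generating function. Then (see~\cite{woessbook})
\begin{align}\label{eq:F}
F_z(gh)\geq F_z(g)F_z(h),\qquad F_z(g)=F_z(g^{-1})\leq 1,\qquad \sum_gF_z(g)^2<\infty.
\end{align}
We also have the Harnack inequality $G(x,y)\leq C^{d(x,x')+d(y,y')}G(x',y')$.

\begin{defn}
For a kernel $M$ let $\|M\|_\Omega$ be the norm of its restriction to $\Omega\times\Omega$ as an operator on $\ell^2(\Omega)$. A set $\Omega\subseteq\Gamma$ is \textit{good} if $\|G\|_\Omega<\infty$.
\end{defn}

Thus a walk is untrapped if and only if all proper parabolic subgroups are good. We will use the following observation twice. If $M\geq 0$ and $R=\sum_nM^n$ is bounded, then $(n+1)M^n\leq R^2$, and so
\begin{align}\label{eq:radius}
\text{$M$ has spectral radius less than $1$.}
\end{align}

\begin{lemma}\label{lem:good}
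Let $\cE(f)=\langle(1-\mu)f,f\rangle$, and let $\Omega\subseteq\Gamma$.
\begin{enumerate}
\item $\|G\|_\Omega$ is the best constant in the Hardy inequality $\|f\1_\Omega\|^2\leq C\cE(f)$, $f\in\ell^2(\Gamma)$.
\item Subsets, left translates, finite unions and bounded neighbourhoods of good sets are good. Also $\|G_z\|_{\Omega\cup\Omega'}\leq\|G_z\|_\Omega+\|G_z\|_{\Omega'}$.
\item Let $K(x,y)$ be the total weight of the nontrivial paths from $x\in\Omega$ to $y\in\Omega$ with no intermediate point in $\Omega$. Then $\Omega$ is good if and only if $\|K\|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z<1$ we have $\|G_z\|_\Omega=\|G_z^{1/2}\1_\Omega G_z^{1/2}\|$, which is the best constant in $\|f\1_\Omega\|^2\leq C\langle(1-z\mu)f,f\rangle$. This number increases to $\|G\|_\Omega$ as $z\uparrow1$. Since $\langle(1-z\mu)f,f\rangle\geq z\cE(f)$, part~1 follows. Part~2 follows from this description and the Harnack inequality. For part~3, note that $K$ is symmetric and that $G=\sum_nK^n$ on $\Omega$, and apply~(\ref{eq:radius}).
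\end{proof}

\subsection{Products of good sets}

\begin{lemma}\label{lem:decouple}
Let $U$ be good. Suppose that $\|G\|_{\Omega\cap\cC}\leq C$ for every path component $\cC$ of $\Gamma\setminus U$. Then $\Omega$ is good.
\end{lemma}

\begin{proof}
No step joins two different components, so
$$
\sum_{\cC}\cE(f\1_\cC)=\cE(f-f\1_U)\leq 2\cE(f)+4\|f\1_U\|^2\leq(2+4\|G\|_U)\cE(f).
$$
Now $\|f\1_\Omega\|^2\leq\|f\1_U\|^2+C\sum_\cC\cE(f\1_\cC)$, and Lemma~\ref{lem:good} applies.
\end{proof}

\begin{prop}\label{prop:products}
If the walk is untrapped, then every product $\Omega=\Gamma_{J_1}\cdots\Gamma_{J_k}$ of proper parabolic subgroups is good.
\end{prop}

\begin{proof}
We use induction on $k$, and for fixed $k$ on $|J_1|$. The case $k=1$ is the hypothesis, and if $J_1=\emptyset$ the first factor can be dropped. Otherwise, by irreducibility there is $t\notin J_1$ which is not adjacent to some vertex of $J_1$. By induction the set
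$$
\Omega'=\Gamma_{J_1\cap\lk(t)}\Gamma_{J_2}\cdots\Gamma_{J_k}
$$
is good. So is $U=N(A)$, where $A=\Gamma_{S\setminus\{t\}}$.

For $x\notin A$ let $\tau$ be the first syllable of $x$ with label $t$, and let $H(x)$ be the corresponding wall. This is the first vertex after $A$ on the geodesic from $A$ to $xA$ in $\cT$. It is constant along edges of the Cayley graph that avoid $A$, and hence on each path component of $\Gamma\setminus U$. The product $g$ of the syllables smaller than $\tau$ is the gate of $1$ in $H(x)$, so it too depends only on the component.

Suppose that $x\in\Omega$, and write $x=x_1\cdots x_k$ as a reduced word with $x_i\in\Gamma_{J_i}$. Then $g^{-1}x$ is obtained by deleting the syllables smaller than $\tau$. The syllables of $x_1$ come before $\tau$ in this word, so those that remain are incomparable with $\tau$ and have labels in $\lk(t)$. Thus $x\in g\Omega'$. Each component therefore meets $\Omega$ inside a left translate of $\Omega'$, and Lemma~\ref{lem:decouple} applies.
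\end{proof}

\begin{prop}\label{prop:four}
If $\Omega_4$ is good, then $\Omega_k$ is good for all $k$.
\end{prop}

\begin{proof}
Suppose that $\Omega_k$ is good, with $k\geq 4$, and let $\cC$ be a path component of $\Gamma\setminus N(\Omega_k)$. Pick $x\in\cC$. By Lemma~\ref{lem:star}.2 there is a wall $H$ separating $1$ and $x$ with $d_*(1,H)=k-1$. Then $H\subseteq\Omega_k$, so by (W1) it does not separate the ends of any step in $\cC$. Hence $H$ separates $1$ from every $y\in\cC$. If $y\in\cC\cap\Omega_{k+1}$, then Lemma~\ref{lem:star}.1 gives $d_*(H,y)\leq 3$. So $\cC\cap\Omega_{k+1}\subseteq h\Omega_4$ for any $h\in H$, and $\Omega_{k+1}$ is good by Lemma~\ref{lem:decouple}.
\end{proof}

\subsection{Exponential decay}

For $\varepsilon\geq 0$ put $G^\varepsilon(x,y)=e^{\varepsilon d(x,y)}G(x,y)$. The following estimate is in the spirit of Combes and Thomas~\cite{CT}. The usual spectral gap is absent here, and a Hardy inequality on the relevant walls takes its place.

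\begin{prop}\label{prop:decay}
Let $\Pi$ be a finite union of products of parabolic subgroups, and suppose that $\Pi\Omega_1$ is good. Then there is $\varepsilon>0$ such that $G^\varepsilon$ is bounded on every bounded neighbourhood of~$\Pi$.
\end{prop}

\begin{proof}
Let $K$ be the first return kernel of the good set $U=N(\Pi\Omega_1)$, and let $x,y\in\Pi$. A wall separating $x$ and $y$ separates $1$ from one of them. As $\Pi$ is closed under taking prefixes, such a wall meets $\Pi$, and so lies in $\Pi\Omega_1$. By (W1) and~(\ref{eq:walls}), one step changes the sum of $d_H(x,\cdot)$ over these walls by at most $L$, and does not change it unless the step starts in $U$. So every path from $x$ to $y$ has at least $d(x,y)/L$ steps starting in $U$. Hence
$$
G^\varepsilon(x,y)\leq\sum_{n\geq 0}e^{\varepsilon Ln}K^n(x,y).
$$
The right hand side is a bounded operator if $e^{\varepsilon L}\|K\|<1$. The Harnack inequality extends the bound to neighbourhoods of~$\Pi$.
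\end{proof}

In particular, on such a neighbourhood the part of $G$ with $d(x,y)>R$ has norm $O(e^{-\varepsilon R})$.

\section{The local limit theorem}\label{sect:4}

\subsection{The edge of the spectrum and the proof of Theorem~\ref{thm:LLT}}

Let $\nu_{x,y}$ be the spectral measure of $\mu$ at $(x,y)$. Thus $\nu_{x,y}$ is a signed measure on $[-1,1]$, and $p^{(n)}(x,y)=\vrho^n\int\lambda^n\,d\nu_{x,y}(\lambda)$. The main result of this section is the following.

\begin{thm}\label{thm:edge}
Suppose that the walk is untrapped. In a neighbourhood of $1$, the measure $\nu_{x,y}$ has a density $\sqrt{1-\lambda}\,\varphi_{x,y}(\lambda)$, where $\varphi_{x,y}$ is analytic at $1$ and $\varphi_{x,y}(1)>0$.
\end{thm}

The proof occupies Sections~\ref{sect:fixed} to~\ref{sect:fold}. We first deduce the local limit theorem.

\begin{proof}[Proof of Theorem~\ref{thm:LLT}]
By Watson's lemma, the contribution of a neighbourhood of $1$ to $\int\lambda^n\,d\nu_{x,y}$ has an expansion in the powers $n^{-3/2-j}$, $j\geq 0$, with positive leading coefficient.

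If the walk is aperiodic, then $c=\mu^k(1,1)>0$ for some odd $k$. The kernel $\mu^k-c$ is symmetric and nonnegative, so its norm equals the top of its spectrum, which is $1-c$. Hence $-1$ is not in the spectrum of $\mu$, and the rest of the integral is exponentially small.

If the period is $2$, then $\nu_{x,y}$ is even or odd under $\lambda\mapsto-\lambda$, according to the parity of the paths from $x$ to $y$. For $n$ of this parity, the two ends of the spectrum contribute equally.
\end{proof}

We may replace $\mu$ by $((1+\mu)/2)^k$ when proving Theorem~\ref{thm:edge}. Indeed the two forms $\cE$ are comparable, so the good sets do not change, and $\lambda\mapsto((1+\lambda)/2)^k$ is injective on $[-1,1]$ with an analytic inverse near $1$. So we assume in the rest of this section that the walk is untrapped and that $\mu(a)>0$ for all $a\in\Sigma$. By Propositions~\ref{prop:products} and~\ref{prop:decay}, every finite union of products of proper parabolic subgroups then satisfies the conclusion of Proposition~\ref{prop:decay}.

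\subsection{A fixed point equation}\label{sect:fixed}

We use the notation of Section~\ref{sect:tree}, and write $D=D_B$. For a sector $D'$ let $\partial D'$ be the set of points of $D'$ from which one step can leave $D'$. Then $\partial D\subseteq N(B)$, so $B$ has finitely many orbits on $\partial D$. Also, each point of $\Gamma$ lies in $\partial D'$ for a bounded number of sectors~$D'$.

Consider the $B$-invariant complex kernels $b$ on $\partial D\times\partial D$, and define $\|b\|$ to be the operator norm of the kernel $|b(x,y)|$. Let $\fB$ be the closure, in this norm, of the kernels of finite range. It is a Banach lattice. Each $b\in\fB$ gives, by translation, a kernel $b_{D'}$ on the boundary of every sector~$D'$.

Let $g(z)$ be the Green function $G_z$ of the walk killed on leaving $D$, restricted to $\partial D\times\partial D$. We have $0\leq g(z)\leq G$. By Proposition~\ref{prop:decay} the tails of $g(z)$ are small uniformly in $z\leq 1$. Hence
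\begin{align}\label{eq:gconv}
g(z)\in\fB\quad\text{for $0\leq z\leq 1$},\qquad\text{and}\qquad \|g(z)-g(1)\|\to0\quad\text{as $z\uparrow1$}.
\end{align}

Let $V$ be the union of $A$ and the boundaries of the children of $D$. It contains $\partial D$, and it is good because $V\subseteq N(A\Gamma_t)$. Let $\mu_\times$ be the restriction of $\mu$ to the steps in $D$ whose ends do not lie in the same child. Both ends of such a step belong to $V$. For $b\in\fB$ let $\hat b$ be the block diagonal kernel on $V$ which is the identity on $A$ and is $b_{D'}$ on the boundary of each child $D'$. Define
\begin{align}\label{eq:Psi}
\Psi(z,b)=\sum_{n\geq 0}\hat b\,(z\mu_\times\hat b)^n\Big|_{\partial D\times\partial D}.
\end{align}
Cutting a path in $D$ at its $\mu_\times$-steps shows that
\begin{align}\label{eq:fixed}
g(z)=\Psi(z,g(z))\qquad\text{for $0\leq z\leq 1$}.
\end{align}

\begin{lemma}\label{lem:analytic}
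The map $\Psi$ is holomorphic, with values in $\fB$, on a neighbourhood of $(1,g(1))$ in $\mathbb{C}\times\fB$. For all $x,y\in\Gamma$ there is a holomorphic function $\Xi_{x,y}$ on such a neighbourhood with $G_z(x,y)=\Xi_{x,y}(z,g(z))$. Its derivative at $(1,g(1))$ is positive in every direction $h\in\fB$ whose entries are all positive.
\end{lemma}

\begin{proof}
Let $\hat g=\widehat{g(1)}$ and $M=\mu_\times\hat g$. The diagonal entries of $\hat g$ are at least $1$, so on $V$ we have $\sum_nM^n\leq\sum_n\hat gM^n\leq G$. By~(\ref{eq:radius}), $M$ has spectral radius less than $1$. The kernel $z\mu_\times\hat b$ is dominated in absolute value by $|z|\mu_\times(\hat g+|\hat b-\hat g|)$, which is close to $M$ in norm when $(z,b)$ is close to $(1,g(1))$. So~(\ref{eq:Psi}) converges uniformly near this point. Each term is a continuous polynomial map which preserves kernels of finite range, and so takes values in~$\fB$.

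For the second statement, choose a finite subtree of $\cT$ containing $xA$ and $yA$, and let $X$ be the union of the cosets of $A$ that it contains. Then $\Gamma\setminus X$ is a disjoint union of sectors, and the union of $X$ with their boundaries is good. Define $\Xi_{x,y}$ as the $(x,y)$ entry of the series~(\ref{eq:Psi}) for this decomposition of $\Gamma$. The same argument applies. The series has nonnegative coefficients, and some path from $x$ to $y$ visits one of the sectors, which gives the last claim.
\end{proof}

\subsection{The linearised equation}

Let $\Phi_z$ be the derivative of $\Psi$ in the variable $b$ at $(z,g(z))$, for real $z\leq 1$ close to $1$, and put $\Phi=\Phi_1$. By~(\ref{eq:gconv}), $\Phi_z\to\Phi$ in norm as $z\uparrow1$.

Let $Z_n$ be the set of descendants of $D$ in generation $n$. These sectors are pairwise disjoint. For $D'\in Z_n$, $x\in\partial D$ and $y\in\partial D'$, let $Q_{D'}(x,y)$ be the total weight, with a factor $z$ for each step, of the paths in $D$ from $x$ to $y$ that are either trivial or end with a step entering $D'$ from outside. Then $0\leq Q_{D'}\leq G_z$, and
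\begin{align}\label{eq:Phi}
\Phi_z^n(b)=\sum_{D'\in Z_n}Q_{D'}\,b_{D'}\,Q_{D'}^{\mathsf T}.
\end{align}
For $n=1$ this is obtained by differentiating~(\ref{eq:Psi}). The general case follows by splitting a path at its last entrance to the child of $D$ that contains~$D'$.

\begin{prop}\label{prop:qc}
The essential spectral radius of $\Phi$ is less than~$1$.
\end{prop}

\begin{proof}
Call a sector $D_{gB}$ \textit{parallel} if $B\cap gBg^{-1}\neq\{1\}$. Split~(\ref{eq:Phi}), at $z=1$, as $\Phi^n=\Phi'+\Phi''$, where $\Phi''$ is the sum over the parallel sectors.

The boundaries of the sectors in $Z_n$ lie in $N((A\Gamma_t)^n B)$. By Proposition~\ref{prop:decay}, $\Phi'$ is therefore the norm limit, as $R\to\infty$, of the maps obtained by deleting all entries $Q_{D'}(x,y)$ with $d(x,y)>R$. Fix $R$. Only finitely many $B$-orbits of sectors have their boundary within distance $R$ of $\partial D$. If $D'=D_{gB}$ is not parallel, then only finitely many points of $\partial D'$ lie within distance $R$ of $\partial D$, because bounded neighbourhoods of $B$ and $gB$ have finite intersection. So the truncated map depends on finitely many entries of $b$. Hence $\Phi'$ is a compact operator on~$\fB$.

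Now let $D_{gB}$ be parallel. Applying Lemma~\ref{lem:parallel} to a shortest element of $BgB$ shows that $gB$ is contained in
$$
\Pi=\bigcup_{u\in\lk(t)}B\,\Gamma_{\lk(u)}\,B,
$$
and this set does not depend on $n$. The sectors in $Z_n$ are at distance at least $n-L$ from $\partial D$. Proposition~\ref{prop:decay} for $\Pi$ gives $\|\Phi''\|\leq Ce^{-2\varepsilon n}$, with $C$ and $\varepsilon$ independent of $n$. This is less than $1$ for large~$n$.
\end{proof}

\begin{prop}\label{prop:PF}
The number $1$ is an algebraically simple isolated eigenvalue of $\Phi$. It has an eigenvector $h$ whose entries are all positive, and an eigenfunctional $\ell$ such that $\ell(b)>0$ for all nonzero $b\geq 0$.
\end{prop}

\begin{proof}
By~(\ref{eq:Phi}) we have $\|\Phi_z^n\|\leq\|G_z\|^2$ for all $n$ when $z<1$, so $\Phi_z$ has spectral radius at most $1$. By Proposition~\ref{prop:qc}, any spectral value of $\Phi$ of modulus greater than $1$ is an isolated eigenvalue of finite multiplicity, and would persist for $\Phi_z$ with $z$ near $1$. So the spectral radius of $\Phi$ is at most~$1$.

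If it were less than $1$, then~(\ref{eq:gconv}), (\ref{eq:fixed}) and the implicit function theorem would continue $g(z)$ analytically across $z=1$. By Lemma~\ref{lem:analytic} the same would hold for $G_z(1,1)$. This contradicts Pringsheim's theorem, as that series has nonnegative coefficients and radius of convergence~$1$.

So $\Phi$ is a positive operator with spectral radius $1$ on a Banach lattice. Hence $1$ is in its spectrum~\cite[Proposition~V.4.1]{schaefer}, and by Proposition~\ref{prop:qc} it is a pole of the resolvent. The leading Laurent coefficient is a nonzero positive operator. This gives nonzero $h\geq 0$ and $\ell\geq 0$ with $\Phi h=h$ and $\ell\Phi=\ell$.

Let $n>L$ and $D'\in Z_n$. Each $y\in\partial D'$ can be entered from a point of $D\setminus D'$, and $D$ is connected. So all entries of $Q_{D'}$ are positive, and $\Phi^n$ maps each nonzero $b\geq 0$ to a kernel with all entries positive. Since kernels of finite range are dense in $\fB$, the stated positivity of $h$ and $\ell$ follows.

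Finally, let $b$ be real, with $\Phi b=b$ and $\ell(b)=0$. Its positive and negative parts satisfy $b^\pm\leq\Phi b^\pm$, and applying $\ell$ shows that equality holds. So each of $b^\pm$ is either zero or everywhere positive. Thus one of them vanishes, and then $b=0$. Hence the eigenspace is spanned by $h$. As $\ell(h)>0$, there is no Jordan block.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:edge}}\label{sect:fold}

Normalise $\ell(h)=1$, and write $b=g(1)+\xi h+b'$ with $\xi\in\mathbb{C}$ and $b'\in\ker\ell$. By Propositions~\ref{prop:qc} and~\ref{prop:PF}, the operator $1-\Phi$ is invertible on $\ker\ell$. So the component of the equation $b=\Psi(z,b)$ in $\ker\ell$ has a unique small solution $b'=b'(z,\xi)$. It is holomorphic, and is $O(|z-1|+|\xi|^2)$. Since $\ell\Phi=\ell$, the remaining scalar equation reads
$$
0=\alpha(z-1)+\beta\xi^2+O\big(|z-1|^2+|\xi||z-1|+|\xi|^3\big),
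$$
where $\alpha=\ell(\partial_z\Psi)$ and $\beta=\frac12\ell(\partial_b^2\Psi(h,h))$, the derivatives being taken at $(1,g(1))$. The series~(\ref{eq:Psi}) has nonnegative coefficients, and there are paths from $\partial D$ to $\partial D$ in $D$ that enter a child twice. So $\alpha>0$ and $\beta>0$. Therefore the solutions near $(1,g(1))$ form a holomorphic curve parametrised by $\xi$, on which
$$
z=1-(\beta/\alpha)\xi^2+O(\xi^3).
$$

By~(\ref{eq:gconv}) and~(\ref{eq:fixed}), the point $(z,g(z))$ lies on this curve when $z<1$ is close to $1$. Its parameter $\xi=\ell(g(z)-g(1))$ is negative. Hence $\xi$ is a holomorphic function of $\sqrt{1-z}$, with leading term $-\sqrt{\alpha/\beta}\sqrt{1-z}$. Lemma~\ref{lem:analytic} now gives
\begin{align}\label{eq:sqrt}
G_z(x,y)=f_{x,y}\big(\sqrt{1-z}\,\big),
\end{align}
where $f_{x,y}$ is holomorphic near $0$, has real Taylor coefficients, and satisfies $f_{x,y}'(0)<0$.

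We have $G_z(x,y)=\int(1-z\lambda)^{-1}d\nu_{x,y}(\lambda)$. By the identity theorem, (\ref{eq:sqrt}) holds in a disc around $1$ slit along $[1,\infty)$. The Stieltjes inversion formula shows that, near $1$, the measure $\nu_{x,y}$ has the density
$$
\frac{1}{\pi\lambda}\,\mathrm{Im}\,f_{x,y}\big(-i\sqrt{\lambda^{-1}-1}\,\big).
$$
Only the odd part of $f_{x,y}$ contributes. So the density has the stated form, with $\varphi_{x,y}(1)=-f_{x,y}'(0)/\pi>0$.\qed

\section{A local criterion and the proof of Theorem~\ref{thm:local}}\label{sect:5}

If the walk is untrapped, then $\Omega_4$ is good by Proposition~\ref{prop:products}. In this section we assume that $\Omega_4$ is good. We fix $Y=\Gamma_J$ with $\emptyset\neq J\neq S$, and we show that $Y$ is good. By Propositions~\ref{prop:four} and~\ref{prop:decay}, for each $k$ there is $\varepsilon>0$ such that $G^\varepsilon$ is bounded on $N(\Omega_k)$.

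\subsection{Square summability}

The next lemma adapts a supermultiplicativity argument from~\cite{Go}.

\begin{lemma}\label{lem:l2}
We have $\sum_{y\in Y}G(1,y)^2<\infty$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is infinite. Take $w$ from Lemma~\ref{lem:free}. The elements $y_1wy_2w^{-1}\cdots y_{2m-1}wy_{2m}w^{-1}$, with $m\geq 1$ and $y_i\in Y\setminus\{1\}$, are pairwise distinct. By~(\ref{eq:F}), for $z<1$,
$$
\sum_{m\geq 1}\Big(F_z(w)^2\sum_{y\in Y\setminus\{1\}}F_z(y)^2\Big)^{2m}\leq\sum_{g\in\Gamma}F_z(g)^2<\infty.
$$
So the quantity in brackets is less than $1$. Let $z\uparrow1$, and recall that $G(1,1)<\infty$.
\end{proof}

\subsection{Passing through walls}

Let $\cW$ be the set of walls that have type in $J$ and meet $Y$. For $H\in\cW$ let $\cW_m(H)=\{H'\in\cW\mid d_*(H,H')=m\}$, and define
$$
T_m^H:\ell^2(N(H))\to\bigoplus_{H'\in\cW_m(H)}\ell^2(N(H')),\qquad T_m^Hf=\big((Gf)|_{N(H')}\big)_{H'}.
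$$
Put
$$
\gamma_m=\sup_{H\in\cW}\|T_m^H\|^2\qquad\text{and}\qquad\sigma_m=\sup_{H\in\cW,\ y\in H\cap Y}\|T_m^H\delta_y\|^2.
$$
Let $\gamma_m(\varepsilon)$ be defined like $\gamma_m$, with $G^\varepsilon$ in place of $G$. All the sets involved in $T^H_m$ lie in a translate of $N(\Omega_{m+2})$, and each point of $\Gamma$ lies in boundedly many sets $N(H')$. So $\gamma_m(\varepsilon)<\infty$ for small $\varepsilon$, depending on $m$. Moreover $\gamma_m(\varepsilon)\to\gamma_m$ as $\varepsilon\downarrow0$, because $G^\varepsilon-G\leq(\varepsilon/\varepsilon_0)G^{\varepsilon_0}$ for $\varepsilon\leq\varepsilon_0$.

\begin{lemma}\label{lem:split}
Let $2\leq j\leq m-3$ and $H\in\cW$. Let $f\geq 0$ be a function on $N(H)$, and put $f_{H'}=(Gf)|_{N(H')}$. Then
$$
\|T_m^Hf\|^2\leq\sum_{H'\in\cW_j(H)}\ \sum_{n=m-j-1}^{m-j+1}\|T_n^{H'}f_{H'}\|^2.
$$
The same holds with $G^\varepsilon$ in place of $G$.
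\end{lemma}

\begin{proof}
Let $H''\in\cW_m(H)$. By Lemma~\ref{lem:star}.2 there is a wall $H'$ with $d_*(H,H')=j$ which separates a point of $H\cap Y$ from a point of $H''\cap Y$. Then $H'\in\cW$. As $H'$ has $d_*$-diameter $1$, we have $d_*(H',H'')\geq m-j-1$. So $H'$ meets neither $H$ nor $H''$, and by (W1) it separates every point of $H$ from every point of $H''$. Lemma~\ref{lem:star}.1 then gives $d_*(H',H'')\leq m-j+1$.

Take a path from $N(H)$ to $N(H'')$, and extend it at both ends by a jump of length at most $L$, so that it runs from $H$ to $H''$. The wall $H'$ separates two consecutive points of the extended sequence. Both lie in $N(H')$, and at least one belongs to the original path. Splitting at the first visit to $N(H')$ gives
$$
G(x,x'')\leq\sum_{x'\in N(H')}G(x,x')G(x',x'')\qquad\text{for $x\in N(H)$ and $x''\in N(H'')$}.
$$
The same inequality holds for $G^\varepsilon$, by the triangle inequality. Hence $Gf\leq Gf_{H'}$ on $N(H'')$. Now square and sum over~$H''$.
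\end{proof}

\begin{lemma}\label{lem:tozero}
We have $\gamma_m\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
For $n\in\{2,3,4\}$ split $T_n^H$ into a \textit{near} part, formed by the entries $G(x,x')$ with $d(x,x')\leq R$, and a \textit{far} part. The square of the norm of the far part is at most $\eta_R$, where $\eta_R\to0$ as $R\to\infty$, uniformly in $H$. Below, $C$ denotes constants independent of $R$ and $m$, and $C_R$ denotes constants independent of~$m$.

The near part is concentrated close to $Y$. Indeed, let $H,H'\in\cW$ with $d_*(H,H')\geq 2$. By Lemma~\ref{lem:star}.3 all points of $H$ have the same gate $y(H,H')$ in $H'$. This gate belongs to $Y$, as it lies on a geodesic from $H\cap Y$ to $H'\cap Y$. It also lies on a geodesic from each point of $H$ to each point of $H'$. Therefore
\begin{align}\label{eq:near}
x\in N(H')\ \text{ and }\ d(x,N(H))\leq R\qquad\Longrightarrow\qquad d(x,y(H,H'))\leq R+3L.
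\end{align}

We first show that $\sigma_m\to0$. Let $m\geq 5$, and apply Lemma~\ref{lem:split} with $f=\delta_y$ and $j=m-3$, so that $n\in\{2,3,4\}$. By~(\ref{eq:near}), the near part of $T_n^{H'}$ only uses the values of $f_{H'}=G(\cdot,y)|_{N(H')}$ at points within distance $R+3L$ of $Y$. Points of $N(H')$ are at distance at least $m-3-L$ from $y$. Translating $y$ to $1$, we obtain
$$
\sigma_m\leq C\sum_{\substack{d(x,Y)\leq R+3L\\ d(1,x)\geq m-3-L}}G(1,x)^2+C\eta_R\,\sigma_{m-3}.
$$
Fix $R$ with $C\eta_R\leq\frac12$. The sum tends to $0$ as $m\to\infty$, by Lemma~\ref{lem:l2} and the Harnack inequality. Since every $\sigma_m$ is finite, it follows that $\sigma_m\to0$.

Now apply Lemma~\ref{lem:split} with $j=2$, and write $f_{H'}=f'_{H'}+f''_{H'}$ for the near and far parts of $T_2^Hf$. Then
$$
\sum_{H'}\|f'_{H'}\|^2\leq\gamma_2\|f\|^2\qquad\text{and}\qquad\sum_{H'}\|f''_{H'}\|^2\leq\eta_R\|f\|^2.
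$$
By~(\ref{eq:near}), $f'_{H'}$ is supported in the ball of radius $R+3L$ about $y(H,H')\in H'\cap Y$. The Harnack inequality gives $\|T_n^{H'}f'_{H'}\|^2\leq C_R\,\sigma_n\|f'_{H'}\|^2$. The norm of $T_m^H$ can be tested on nonnegative functions, so
$$
\gamma_m\leq C_R\max_{m-3\leq n\leq m-1}\sigma_n+6\eta_R\max_{m-3\leq n\leq m-1}\gamma_n.
$$
Choosing $R$ with $6\eta_R\leq\frac12$ shows that $\gamma_m\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Choose $j\geq 2$ with $\gamma_j<\frac14$. Then choose $\varepsilon>0$ such that $\gamma_j(\varepsilon)\leq\frac14$ and $\gamma_m(\varepsilon)<\infty$ for $m\leq j+2$. For $m\geq j+3$, Lemma~\ref{lem:split} gives
$$
\gamma_m(\varepsilon)\leq\tfrac34\max_{m-j-1\leq n\leq m-j+1}\gamma_n(\varepsilon).
$$
So $\gamma_m(\varepsilon)$ decays exponentially. Each point of $Y$ lies in a wall of $\cW$, and hence
$$
\sum_{y\in Y}e^{2\varepsilon d(1,y)}G(1,y)^2\leq\sum_{m\geq 0}\gamma_m(\varepsilon)<\infty.
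$$
By a theorem of Ciobanu, Holt and Rees~\cite{CHR}, a graph product of groups with the rapid decay property has the rapid decay property. That is, there are $C$ and $k$ such that convolution by any function $f$ on $\Gamma$ has norm at most $C\|(1+d(1,\cdot))^kf\|_2$. Applying this to $f=G(1,\cdot)\1_Y$ shows that $Y$ is good.\qed

\appendix
\section{Simple random walk and the proof of Theorem~\ref{thm:SRW}}\label{app:A}

We work under the hypotheses of Theorem~\ref{thm:SRW}. Thus $\mu=\kappa\1_\Sigma$, where $\kappa^{-1}$ is the norm of the adjacency operator of the Cayley graph. Put $m=4(r+1)$. Counting the closed paths $aa^{-1}bb^{-1}$ and $abb^{-1}a^{-1}$ gives $\kappa^{-4}\geq 2|\Sigma|^2-|\Sigma|$. Since $|\Sigma|\geq|S|\geq 2^{27}q^2(r+1)^6$, it follows that
\begin{align}\label{eq:kappa}
\kappa\sqrt{|\Sigma|}\leq 0.85\qquad\text{and}\qquad\kappa qm^3\leq\tfrac1{160}.
\end{align}

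\begin{lemma}\label{lem:diag}
For $0<z<1$ we have $G_z(1,1)\leq 10$.
\end{lemma}

\begin{proof}
Let $f_s=\sum_{a\in\Sigma_s}F_z(a)^2$. The words $a_1\cdots a_n$ with $a_i\in\Sigma_{s_i}$ and $s_{i+1}\notin\st(s_i)$ represent distinct elements. If $\sum_{t\notin\st(s)}f_t\geq 1$ for all $s$, then summing over these words would contradict~(\ref{eq:F}). So this sum is less than $1$ for some $s$. We bound $F_z(a)$ by $1$ when the label of $a$ is in $\st(s)$, and use the Cauchy-Schwarz inequality for the other generators. This bounds the first return generating function:
$$
1-\frac{1}{G_z(1,1)}=z\kappa\sum_{a\in\Sigma}F_z(a)\leq\kappa q(r+1)+\kappa\sqrt{|\Sigma|}\leq 0.9.\qedhere
$$
\end{proof}

Let $\theta(z)=\max_{s}\|G_z\|_{\Gamma_{\lk(s)}}$.

\begin{lemma}\label{lem:boot}
If $0<z<1$ and $\theta(z)\leq 20$, then $\|G_z\|_{\Gamma_J}\leq 15$ whenever $|J|\leq m$.
\end{lemma}

\begin{proof}
The case $J=\emptyset$ is Lemma~\ref{lem:diag}. Otherwise let $Y=\Gamma_J$, and write each $x\in\Gamma$ as $x=yw$, where $y$ is the gate of $x$ in $Y$. A step from $x$ with label $s$ changes the gate if and only if $s\in J$ and $w\in\Gamma_{\lk(s)}$. Let $\mu_\times$ be the restriction of $\mu$ to these steps, and let $U\supseteq Y$ be the set of their ends. Each point is the start of at most $qm$ such steps, so $\|\mu_\times\|\leq\kappa qm$.

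Let $G^\circ$ be the Green function at $z$ of the kernel $\mu-\mu_\times$, restricted to $U$. It is block diagonal, with one block for each gate $y$. That block is supported on $\bigcup_{s\in J}y\Gamma_{\lk(s)}$ and is dominated by $G_z$. By Lemma~\ref{lem:good}.2 we have $\|G^\circ\|\leq 20m$. On $U$,
$$
G_z=\sum_{n\geq 0}G^\circ(z\mu_\times G^\circ)^n=G^\circ+zG^\circ\mu_\times G_z.
$$
By~(\ref{eq:kappa}) we have $\|\mu_\times G^\circ\|\leq\frac12$, and so $\|G_z\|_U\leq 40m$. The restriction of $G^\circ$ to $Y$ is diagonal, with entries at most $10$. Therefore
$$
\|G_z\|_Y\leq 10+20m\cdot\kappa qm\cdot 40m\leq 15.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SRW}]
We use a continuity argument of the kind familiar from the lace expansion~\cite{slade}. The function $\theta$ is continuous on $[0,1)$, and $\theta(0)=1$. By Lemma~\ref{lem:boot} it takes no value in $(15,20]$. So $\theta(z)\leq 15$ for all $z<1$. Applying Lemma~\ref{lem:boot} again and letting $z\uparrow1$, we see that $\Gamma_J$ is good whenever $|J|\leq m$. The set $\Omega_4$ is contained in a finite union of such subgroups, and so it is good. The result follows from Theorems~\ref{thm:local} and~\ref{thm:LLT}.
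\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} Y. Antol\'{\i}n, A. Minasyan, \textit{Tits alternatives for graph products}, J. Reine Angew. Math., 704:55--83, 2015.

\bibitem{BC} J. Behrstock, R. Charney, \textit{Divergence and quasimorphisms of right-angled Artin groups}, Math. Ann., 352:339--356, 2012.

\bibitem{BDM} J. Behrstock, C. Dru\c{t}u, L. Mosher, \textit{Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math. Ann., 344:543--595, 2009.

\bibitem{bougerol} P. Bougerol, \textit{Th\'eor\`eme central limite local sur certains groupes de Lie}, Ann. Sci. \'Ecole Norm. Sup. (4), 14:403--432, 1981.

\bibitem{Ca88} D.I. Cartwright, \textit{Some examples of random walks on free products of discrete groups}, Ann. Mat. Pura Appl., 151:1--15, 1988.

\bibitem{Ca89} D.I. Cartwright, \textit{On the asymptotic behaviour of convolution powers of probabilities on discrete groups}, Monatsh. Math., 107:287--290, 1989.

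\bibitem{CS} D.I. Cartwright, P.M. Soardi, \textit{Random walks on free products, quotients and amalgams}, Nagoya Math. J., 102:163--180, 1986.

\bibitem{CW} D.I. Cartwright, W. Woess, \textit{Isotropic random walks in a building of type $\tilde{A}_d$}, Math. Z., 247:101--135, 2004.

\bibitem{CHR} L. Ciobanu, D.F. Holt, S. Rees, \textit{Rapid decay is preserved by graph products}, J. Topol. Anal., 5:225--237, 2013.

\bibitem{CT} J.M. Combes, L. Thomas, \textit{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys., 34:251--270, 1973.

\bibitem{davis} M.W. Davis, \textit{Buildings are $\mathrm{CAT}(0)$}, in Geometry and Cohomology in Group Theory, London Math. Soc. Lecture Note Ser., 252, 108--123, 1998.

\bibitem{Du} M. Dussaule, \textit{Local limit theorems in relatively hyperbolic groups II: the non-spectrally degenerate case}, Compos. Math., 158:764--830, 2022.

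\bibitem{DG} M. Dussaule, I. Gekhtman, \textit{Stability phenomena for Martin boundaries of relatively hyperbolic groups}, Probab. Theory Related Fields, 179:201--259, 2021.

\bibitem{genevois} A. Genevois, \textit{Cubical-like geometry of quasi-median graphs and applications to geometric group theory}, PhD thesis, Universit\'e Aix-Marseille, 2017.

\bibitem{GMP} L. Gilch, S. M\"uller, J. Parkinson, \textit{Limit theorems for random walks on Fuchsian buildings and Kac-Moody groups}, arXiv:1411.7496.

\bibitem{Go} S. Gou\"ezel, \textit{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc., 27:893--928, 2014.

\bibitem{GL} S. Gou\"ezel, S.P. Lalley, \textit{Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4), 46:129--173, 2013.

\bibitem{green} E.R. Green, \textit{Graph products of groups}, PhD thesis, University of Leeds, 1990.

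\bibitem{HP} F. Haglund, F. Paulin, \textit{Constructions arborescentes d'immeubles}, Math. Ann., 325:137--164, 2003.

\bibitem{KK} S. Kim, T. Koberda, \textit{The geometry of the curve graph of a right-angled Artin group}, Internat. J. Algebra Comput., 24:121--169, 2014.

\bibitem{La93} S.P. Lalley, \textit{Finite range random walk on free groups and homogeneous trees}, Ann. Probab., 21:2087--2130, 1993.

\bibitem{La04} S.P. Lalley, \textit{Algebraic systems of generating functions and return probabilities for random walks}, in Dynamics and Randomness II, Kluwer, 2004.

\bibitem{P3} J. Parkinson, \textit{Isotropic random walks on affine buildings}, Ann. Inst. Fourier, 57:379--419, 2007.

\bibitem{Psurvey} J. Parkinson, \textit{Buildings, groups of Lie type, and random walks}, arXiv:1803.10880.

\bibitem{PS} J. Parkinson, B. Schapira, \textit{A local limit theorem for random walks on the chambers of $\tilde{A}_2$ buildings}, Progress in Probability, 64, Birkh\"auser, 15--53, 2011.

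\bibitem{schaefer} H.H. Schaefer, \textit{Banach Lattices and Positive Operators}, Springer, 1974.

\bibitem{slade} G. Slade, \textit{The Lace Expansion and its Applications}, Lecture Notes in Mathematics, 1879, Springer, 2006.

\bibitem{Vo} D. Voiculescu, \textit{The coalgebra of the free difference quotient and free probability}, Internat. Math. Res. Notices, 2000(2):79--106.

\bibitem{W86} W. Woess, \textit{Nearest neighbour random walks on free products of discrete groups}, Boll. Un. Mat. Ital. B (6), 5:961--982, 1986.

\bibitem{woessbook} W. Woess, \textit{Random Walks on Infinite Graphs and Groups}, Cambridge Tracts in Mathematics, 138, Cambridge University Press, 2000.

\end{thebibliography}
\end{document}
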